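\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Orth}{\mathrm O}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Free cohomology algebras of orthogonal modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

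\begin{abstract}
We determine the rational homotopy type of the limit of the modular varieties attached to the even unimodular lattices of signature $(n,2)$. Its cohomology is a free algebra. Its homotopy group in degree $2g$, tensored with $\CC$, is a space of meromorphic Siegel modular forms of genus $g$ that vanish on all products. We also prove that for every large $n$ the cohomology ring of the individual modular variety is free through degree $16$. This bound is sharp because of a relation caused by the lattice $E_8$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

For $n\equiv 2 \bmod 8$, $n\ge 10$, let $Y_n=\Orth^+(\II_{n,2})\backslash\cD(\II_{n,2})$ be the modular variety of the even unimodular lattice of signature $(n,2)$. Adding a positive-definite even unimodular lattice $\Lambda$ defines a map $Y_n\to Y_{n+\rk\Lambda}$. Choose a sequence $\Lambda_1,\Lambda_2,\dots$ in which every nonzero such lattice occurs infinitely often. We call
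$$2U\oplus\Lambda_1\subseteq 2U\oplus\Lambda_1\oplus\Lambda_2\subseteq\cdots$$
the \emph{universal tower}, since every even lattice of signature $(m,2)$ embeds in it. Let $Y_\infty$ be the homotopy colimit of its modular varieties.

Let $M_k(g)$ be the space of Siegel modular forms of weight $k$ for $\mathrm{Sp}_{2g}(\ZZ)$. Let $M^\theta(g)$ be the space of meromorphic forms of weight two that can be written $F/\theta_\Lambda$, where $F$ is a Siegel modular form and $\theta_\Lambda$ is the theta series of a positive-definite even unimodular lattice. We denote by $P_k(g)\subseteq M_k(g)$ and $P^\theta(g)\subseteq M^\theta(g)$ the subspaces of forms that vanish on $\HH_a\times\HH_{g-a}$ for all $0<a<g$. Our main result is the following.

\begin{theorem}\label{th:stable}
\noindent
\begin{itemize}
\item[(i)] $H_{2g}(Y_\infty,\CC)\cong M^\theta(g)$ for all $g$, and the odd homology with complex coefficients vanishes.
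\item[(ii)] $Y_\infty$ is simply connected and is rationally a product of Eilenberg--MacLane spaces. For every $g\ge1$,
$$\pi_{2g}(Y_\infty)\otimes\CC\cong P^\theta(g),\qquad \pi_{2g+1}(Y_\infty)\otimes\CC=0.$$
In particular $H^*(Y_\infty,\CC)$ is a completed free commutative algebra, namely the graded dual of the coalgebra $\Sym\big(\bigoplus_{g\ge1} P^\theta(g)\big)$.
\end{itemize}
\end{theorem}

For a single variety $Y_n$ the same description holds up to a definite degree and then fails.

\begin{theorem}\label{th:finite}
Put $k=1+n/2$.
\begin{itemize}
\item[(i)] If $n$ is sufficiently large, then $H^*(Y_n,\CC)$ is a polynomial algebra through degree $16$. Moreover $\pi_{2g}(Y_n)\otimes\CC\cong P_k(g)$ and $\pi_{2g-1}(Y_n)$ is finite for $1\le g\le 8$.
\item[(ii)] If $n\ge34$, then there are nonzero classes of degrees $16$ and $4$ whose product is zero. If also $n\equiv10\bmod 24$, then there are such classes of degrees $16$ and $2$.
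\item[(iii)] Fix $g\ge9$. As $n\to\infty$, a minimal presentation of $H^*(Y_n,\CC)$ has $\asymp n^{g(g+1)/2}$ generators and $O(n^{(g-6)(g-5)/2})$ relations in degree $2g$.
\item[(iv)] For every $g$, the cup product $\Sym^gH^2(Y_n,\CC)\to H^{2g}(Y_n,\CC)$ is injective when $n$ is sufficiently large. For $g\le8$ it is injective for every $n$.
\end{itemize}
\end{theorem}

Part (iv) says that, in these ranges, every polynomial relation among Heegner divisors in cohomology follows from the linear ones.

Both theorems are deduced from an extension theorem for Siegel modular forms. A \emph{gluing datum} of genus $g$ is a family of modular forms on the products $\HH_a\times\HH_{g-a}$ that satisfies the compatibilities enjoyed by the restrictions of a single form on $\HH_g$ (Definition \ref{def:glue}).

\begin{theorem}\label{th:glue}
Let $g\ge2$ and let $k$ be even.
\begin{itemize}
\item[(i)] If $g\le8$ and $k$ is sufficiently large, then every gluing datum of genus $g$ and weight $k$ extends to a Siegel modular form.
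\item[(ii)] For any $g$ and $k$ there is a positive-definite even unimodular lattice $\Lambda$ such that every gluing datum of genus $g$ and weight $k$ extends after multiplication by $\theta_\Lambda$.
\end{itemize}
\end{theorem}

The difficulty lies at the boundary of the Satake compactification. We treat all genera at once by forming the convolution algebra of distributions with finite support on these compactifications. Its associated graded algebra has an expansion in graphs whose vertices are indecomposable abelian varieties and indecomposable lattices. The connected graphs give free generators, provided that certain spaces of theta functions have no base point at the origin. Such base points first occur in genus $9$, and they always lie on the divisor of a theta series.

Our starting point was the theorem of Wang and Williams \cite{WW} that the simple lattices of signature $(n,2)$ with $3\le n\le10$ have free algebras of modular forms for their maximal reflection groups. In topological terms, a free algebra forces the modular variety to have the cohomology of a projective space in low degrees, while simplicity is a condition on divisors, governed by Borcherds' obstruction space in weight $1+n/2$ \cite{Bo}. Free algebras of modular forms do not occur for $n>10$ \cite{VS} and are finite in number for $n\ge3$ \cite{LW}, so one has to ask what structure replaces them in large dimension. The theorems above answer this for unimodular lattices. Borcherds' space, together with the Eisenstein series, is $\pi_2\otimes\CC$. It is the first of a sequence of obstruction spaces, one in each genus, and in the limit these generate the cohomology freely. The second of them explains why the simple lattices $\II_{18,2}$ and $\II_{26,2}$ have no free algebra of modular forms (Remark \ref{rk:simple}).

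Theorem \ref{th:stable} is an analogue of Borel's computation of the stable cohomology of arithmetic groups \cite{Bor} and of the Madsen--Weiss theorem \cite{MW}. Borel's theorem requires the rank to grow, whereas here it stays equal to two. The additive structure of the cohomology is essentially known. Special cycles are coefficients of Siegel modular forms by Kudla--Millson \cite{KM}, and they span the cohomology in low degrees by Bergeron--Li--Millson--Moeglin \cite{BLMM}, whose work uses Arthur's classification. Bruinier--Zuffetti \cite{BZ} reduce the dimension of their span to the injectivity of the Kudla--Millson lift, for which see \cite{BF} in genus one and \cite{KZ} in genus two. In \S\ref{sec:additive} we assemble the additive statement that we need from known results. As far as we know, the freeness of the ring, the higher homotopy groups and Theorem \ref{th:glue} for general $g$ are new. Our use of indecomposable lattices has a precedent in Freitag's description of stable Siegel modular forms \cite{Fr}. The geometry near products in the interior of $\mathcal A_g$ is studied in \cite{GSM}.

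The lower bounds on $n$ and $k$ implicit in the words ``sufficiently large'' come from Serre vanishing, and we have not made them explicit. Unimodularity cannot be dropped (Remark \ref{rk:nonuni}).

\section{Preliminaries}

Homology and cohomology have complex coefficients unless stated otherwise. The weight $k$ is always even.

\subsection{Gluing data and free algebras}

Let $C=\bigoplus_{g\ge0}C_g$ be a graded cocommutative coalgebra with $C_0=\CC$, and let $\rho_{a,b}:C_{a+b}\to C_a\otimes C_b$ be the components of its coproduct. For $g\ge1$ the space $P_g\subseteq C_g$ of \emph{primitive} elements is the common kernel of the $\rho_{a,b}$ with $a,b\ge1$. Put $P=\bigoplus P_g$. Our examples are $\bigoplus_gM_k(g)$ and $\bigoplus_gM^\theta(g)$, where $\rho_{a,b}$ is restriction to $\HH_a\times\HH_b$. The second example makes sense because $\rho_{a,b}\theta_\Lambda=\theta_\Lambda\otimes\theta_\Lambda$.

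\begin{definition}\label{def:glue}
A \emph{gluing datum} of genus $g$ is a family $f_{a,b}\in C_a\otimes C_b$, indexed by $a,b\ge1$ with $a+b=g$, such that $f_{b,a}$ is obtained from $f_{a,b}$ by swapping the factors and
$$(\rho_{a,b}\otimes1)f_{a+b,c}=(1\otimes\rho_{b,c})f_{a,b+c}\qquad(a,b,c\ge1,\ a+b+c=g).$$
It \emph{extends} if $f_{a,b}=\rho_{a,b}F$ for some $F\in C_g$. We write $\Ob_g(C)$ for the space of gluing data modulo those that extend.
\end{definition}

If the $C_g$ are finite-dimensional, then a gluing datum is the same as a bilinear form $\beta$ of total degree $g$ on the positive-degree part of the dual algebra $C^*$ that satisfies
\begin{equation}\label{eq:beta}
\beta(r,r')=\beta(r',r),\qquad\beta(rr',r'')=\beta(r,r'r'').
\end{equation}

\begin{lemma}\label{lem:mono}
Suppose $\beta$ satisfies \eqref{eq:beta} on the positive-degree part of a commutative graded algebra, and let $r_1,\dots,r_m$ have positive degree. Then $\beta(\prod_{i\in I}r_i,\prod_{i\notin I}r_i)$ has the same value for all nonempty proper subsets $I\subset\{1,\dots,m\}$.
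\end{lemma}
\begin{proof}
By the second identity it equals $\beta(r_i,\prod_{j\ne i}r_j)$ for every $i\in I$. By symmetry the same is true for every $i\notin I$.
\end{proof}

\begin{lemma}\label{lem:free}
\noindent
\begin{itemize}
\item[(i)] If the $C_g$ are finite-dimensional, then a minimal presentation of $C^*$ has $\dim P_g$ generators and $\dim\Ob_g(C)$ relations in degree $g$.
\item[(ii)] Let $\psi:C\to\Sym(P)$ be a map of graded coalgebras that is the identity on $P$. If $\Ob_h(C)=0$ for $2\le h\le g$, then $\psi$ is bijective in degrees at most $g$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The indecomposable quotient of $C^*$ is dual to $P$. Write $C^*=S/J$ with $S$ a polynomial algebra and $J\subseteq S_+^2$. By Lemma \ref{lem:mono}, a gluing datum pulls back to $\beta(r,r')=\ell(rr')$ for a unique functional $\ell$ on $(S_+^2)_g$. The functionals that occur are those that vanish on $S_+J$, and the datum extends if and only if $\ell$ vanishes on $J$. Hence $\Ob_g(C)$ is dual to $(J/S_+J)_g$.

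(ii) Suppose that $\psi$ is bijective in degrees less than $h\le g$. An element of $C_h$ killed by $\psi$ is then primitive, and so it is zero. For $p\in\Sym(P)_h$, the elements $\rho_{a,b}p$ correspond to a gluing datum for $C$, which extends to some $F\in C_h$. Then $p-\psi(F)$ is primitive in $\Sym(P)$. It therefore lies in $P$, which is in the image of $\psi$.
\end{proof}

\subsection{Special cycles}

Let $L=\II_{n,2}$ and $k=1+n/2$. We fix a neat normal congruence subgroup $\Gamma'\le\Orth^+(L)$ and identify $H^*(Y_n)$ with the $\Orth^+(L)$-invariants in the cohomology of $Y'=\Gamma'\backslash\cD(L)$. Let $\lambda$ be the Chern class of the line bundle $\mathcal L$ of modular forms of weight one, and let $\Omega$ be the invariant Chern form of $\mathcal L^{-1}$.

Let $T$ be an even positive-semidefinite $g\times g$ matrix of rank $r$. Consider the tuples $x\in L^g$ with Gram matrix $T$ whose span has dimension $r$. The sum of the subdomains $\cD_x=x^\perp\cap\cD(L)$ defines a cycle of codimension $r$ on $Y'$. We write $\mathrm{vol}(T)$ for the integral of $\Omega^{n-r}$ over this cycle, and $Z(T)\in H^{2g}(Y_n)$ for its class multiplied by $(-\lambda)^{g-r}$. Put
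$$Z_g(\tau)=\sum_TZ(T)e^{\pi i\tr(T\tau)},\qquad\tau\in\HH_g.$$

\begin{theorem}\label{th:KM}
\noindent
\begin{itemize}
\item[(i)] $Z_g\in M_k(g)\otimes H^{2g}(Y_n)$, and $Z_{a+b}(\tau_1\oplus\tau_2)=Z_a(\tau_1)\cup Z_b(\tau_2)$.
\item[(ii)] The series $Z_g$ of $L\oplus\Lambda$ pulls back to $\theta_\Lambda Z_g$ on $Y_n$.
\item[(iii)] If $k>g+1$, then $\sum_T\mathrm{vol}(T)e^{\pi i\tr(T\tau)}$ is a nonzero multiple of the Siegel Eisenstein series $E_k^{(g)}$.
\end{itemize}
\end{theorem}
\begin{proof}
Part (i) is due to Kudla and Millson \cite{KM}; see Theorem 3.1 and (3.8) of \cite{Ku}. Part (ii) is the pullback formula of \cite[\S3]{YZZ}. Part (iii) is the Siegel--Weil formula in the form of \cite[Theorem 4.1]{Ku}.
\end{proof}

\begin{theorem}\label{th:BLMM}
Let $i<n/2$. If $i$ is odd, then $H^i(Y')=0$. If $i=2g$, then $H^i(Y')$ is spanned by the classes $\lambda^{g-r}[\cD_S]$, where $S\subseteq L$ is a positive-definite primitive sublattice of rank $r\le g$ and $[\cD_S]$ is the class of the image of $S^\perp\cap\cD(L)$.
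\end{theorem}
\begin{proof}
In these degrees the cohomology agrees with $L^2$-cohomology, and by \cite{VZ} only the Hodge types $(g,g)$ occur. The rational classes of type $(g,g)$ are spanned by special cycles for $g<(n+1)/3$. See \cite{BLMM} for the first and the last of these facts.
\end{proof}

\begin{theorem}\label{th:GB}
If $k>2g+1$, then the tensor $\rho_{g,g}E_k^{(2g)}\in M_k(g)\otimes M_k(g)$ is nondegenerate.
\end{theorem}
\begin{proof}
This follows from the pullback formula of Garrett \cite{Ga} and B\"ocherer \cite{Boe}. The space $M_k(g)$ has a basis of Klingen Eisenstein series attached to cuspidal eigenforms of genus $s\le g$. The formula shows that the tensor is diagonal in such a basis. Its entries are nonzero multiples of the values at $k-s$ of the standard $L$-functions, and these are given by convergent Euler products because $k-s>s+1$.
\end{proof}

\subsection{Fourier--Jacobi expansions}\label{sec:FJ}

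Let $X_g=\mathcal A_g\sqcup\dots\sqcup\mathcal A_0$ be the Satake compactification and let $\cM_k$ be the coherent sheaf of modular forms of weight $k$ on it, so that $H^0(X_g,\cM_k)=M_k(g)$. If $\nu$ is sufficiently divisible, then $\cM_\nu$ is an ample line bundle and $\cM_{k+\nu}=\cM_k\otimes\cM_\nu$. Products of abelian varieties define finite morphisms $m_{a,b}:X_a\times X_b\to X_{a+b}$, which we write as $(x,y)\mapsto xy$. Restriction of modular forms is induced by maps $\cM_k\to m_{a,b*}(\cM_k\boxtimes\cM_k)$.

Let $A$ be the principally polarized abelian variety with period matrix $\tau\in\HH_s$. For an even positive-semidefinite $t\times t$ matrix $T$, let $\Theta(A,T)$ be the space of entire functions on $\CC^{s\times t}$ with
\begin{equation}\label{eq:theta}
\phi(z+\tau a+b)=e^{-\pi i\tr(T(a^\top\tau a+2a^\top z))}\phi(z),\qquad a,b\in\ZZ^{s\times t}.
\end{equation}
We identify a positive-definite $T$ with the lattice that it defines. Then $\Theta(A,T)$ is the space of sections of a line bundle on $A\otimes T$ which is rigidified at the origin and depends functorially on $(A,T)$. It has a basis of theta series $\theta_{T,\mu}(\tau,z)$, indexed by $\mu\in(T'/T)^s$, where $T'$ is the dual lattice.

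If $F$ has genus $g\ge s+t$, we define $\phi_T(F)$ by
$$(\Phi^{g-s-t}F)\begin{pmatrix}\tau&z\\z^\top&\omega\end{pmatrix}=\sum_T\phi_T(F)(\tau,z)\,e^{\pi i\tr(T\omega)},$$
where $\Phi$ is the Siegel operator. A coefficient of singular index is obtained from the coefficient of the nondegenerate quotient lattice by a linear substitution in $z$. For positive-definite $T$, the coefficient $\phi_T(F)$ is an invariant section of an $\mathrm{Sp}_{2s}(\ZZ)\times\Orth(T)$-equivariant vector bundle on $\HH_s$ with fibres $\Theta(A,T)\otimes(\det\operatorname{Lie}A)^{-k}$. Let $\widehat J(A,T)$ be the space of formal sections of this bundle at a period matrix of $A$. The finite group $\Aut(A,T)=\Aut(A)\times\Orth(T)$ acts on it.

\begin{theorem}\label{th:FJ}
Let $x=[A]\in\mathcal A_s\subseteq X_g$. The maps $\phi_T$ define an isomorphism of topological vector spaces
$$\widehat\cM_{k,x}\cong\prod_T\widehat J(A,T)^{\Aut(A,T)},$$
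where $T$ runs over the classes of positive-definite even lattices with $0\le\rk T\le g-s$.
\end{theorem}
\begin{proof}
The completed local rings of the Satake compactification are the rings of invariant formal Fourier--Jacobi series; see \cite[Chapter V, \S2]{FC} and \cite[Proposition 7.2.3.16]{Lan}. We apply this at a principal level $N\ge3$, where the sheaf of forms of weight $k$ is invertible, and take invariants under the covering group. The topologies agree by Chevalley's lemma.
\end{proof}

\section{Homology classes as Siegel modular forms}\label{sec:additive}

Define $\kappa_g:H_{2g}(Y_n)\to M_k(g)$ by $\kappa_g(c)=\langle Z_g,c\rangle$. By Theorem \ref{th:KM}, these maps carry the coproduct to restriction, and they carry the pushforward along $Y_n\to Y_{n+\rk\Lambda}$ to multiplication by $\theta_\Lambda$.

\begin{lemma}\label{lem:Sigma}
For $g\le n-2$ there is a class $\Sigma_g\in H_{2g}(Y_n)$ with $\langle Z(T),\Sigma_g\rangle=\mathrm{vol}(T)$ for all $T$ of size $g$. In particular $\lambda^g\ne0$, and $Z(T)\ne0$ whenever its cycle is nonempty.
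\end{lemma}
\begin{proof}
Embed the Baily--Borel compactification of $Y'$ by $\mathcal L^N$ and intersect $n-g$ general hyperplanes. The boundary has dimension one, so the intersection is a compact subvariety of $Y'$. By \cite{Mu}, the $\mathcal L$-degree of the closure of a special cycle is the integral over it of the top power of $-\Omega$. We can therefore take $\Sigma_g$ to be the image of the class of this subvariety, divided by $(-N)^{n-g}$.
\end{proof}

\begin{theorem}\label{th:additive}
If $n>4g$, then $\kappa_g$ is an isomorphism.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:Sigma} and Theorem \ref{th:KM}, the function $\langle Z_g(\tau_1)\cup Z_g(\tau_2),\Sigma_{2g}\rangle$ is a nonzero multiple of $E_k^{(2g)}(\tau_1\oplus\tau_2)$. Its Fourier coefficients with respect to $\tau_2$ are the forms $\kappa_g(Z(T)\cap\Sigma_{2g})$. They span $M_k(g)$ by Theorem \ref{th:GB}, so $\kappa_g$ is surjective.

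For injectivity we must show that the $Z(T)$ span $H^{2g}(Y_n)$. (Compare \cite{LY}.) Let $S\subseteq L$ be positive-definite and primitive of rank $r\le g$. By \cite[Theorem 1.14.4]{Ni}, the primitive sublattices isometric to $S$ form a single $\Orth(L)$-orbit. By \cite[Corollary 1.13.5]{Ni}, the lattice $S^\perp$ contains a copy of $U$. The isometry that is $-1$ on this plane and $+1$ on its complement fixes $S$ and does not lie in $\Orth^+(L)$, so these sublattices form a single $\Orth^+(L)$-orbit. Let $[S]$ be the class of the sum of their cycles. Averaging Theorem \ref{th:BLMM} over $\Orth^+(L)/\Gamma'$ shows that the classes $\lambda^{g-r}[S]$ span $H^{2g}(Y_n)$.

If $T$ is a Gram matrix of $S$, then $Z(T)$ is the sum of $|\Orth(S)|\,[S]$ and a combination of classes $[S_1]$ with $\det S_1<\det S$. By induction, $[S]$ lies in the span of the $Z(T)$ of size $r$. Finally $(-\lambda)^{g-r}Z(T)=Z(T\oplus0)$.
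\end{proof}

\section{Base points of theta functions}

\begin{definition}
A pair $(A,T)$ is \emph{regular} if some $\phi\in\Theta(A,T)$ has $\phi(0)\ne0$. A point $[A]\in\mathcal A_s\subseteq X_g$ is \emph{regular} if $(A,T)$ is regular for all positive-definite even lattices $T$ of rank at most $g-s$.
\end{definition}

Pairs with $A=0$ or $T=0$ are regular. For fixed $A$, the set of regular indices is closed under addition, because theta functions can be multiplied. It is also closed under $T\mapsto K^\top TK$ for any integer matrix $K$, by the substitution $z\mapsto zK^\top$.

\begin{lemma}\label{lem:thetazero}
Every point of $X_g$ that is not regular is a zero of $\theta_\Lambda$ for some positive-definite even unimodular lattice $\Lambda$.
\end{lemma}
\begin{proof}
Suppose $(A,T)$ is not regular, and embed $T$ in such a lattice $\Lambda$. Then $(A,\Lambda)$ is not regular, so $\theta_\Lambda(\tau)=\theta_{\Lambda,0}(\tau,0)=0$.
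\end{proof}

\begin{lemma}\label{lem:regular}
Let $s=\dim A$ and $t=\rk T$. The pair $(A,T)$ is regular in each of the following cases:
$$\text{\rm(a)}\ \ t\le5;\qquad\text{\rm(b)}\ \ s=1,\ t\le7;\qquad\text{\rm(c)}\ \ s=2,\ t=6.$$
Consequently every point of $X_g$ is regular if $g\le8$, and every point outside $X_{g-6}$ is regular if $g\ge9$.
\end{lemma}
\begin{proof}
(a) By a theorem of Mordell and Ko \cite{Ko37}, we can write $T=\sum_i\ell_i\ell_i^\top$ with $\ell_i\in\ZZ^t$. Every even matrix of this shape is a regular index, whatever its size. Indeed, choose a half-integral characteristic $m$ with $\theta[m](\tau,0)\ne0$. The function $\prod_i\theta[m](\tau,z\ell_i)$ satisfies \eqref{eq:theta} up to a sign that depends linearly on $\sum_i\ell_i \bmod 2$. This vector is congruent to the diagonal of $T$, so the sign is trivial.

(b) The vector $(\theta_{T,\mu}(\tau,0))_\mu$ is a nonzero modular form of weight $t/2<4$ for a Weil representation. If it vanishes at $\tau_0$, then it vanishes on the orbit of $\tau_0$. One of the forms $E_4$, $E_6$, $E_4^3-j(\tau_0)\Delta$ has simple zeros on this orbit and no other zeros, even at the cusp. Dividing by it gives a nonzero holomorphic form of negative weight, which is impossible.

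(c) Ko \cite{Ko39} proved that $E_6$ is the only positive-definite integral matrix of size six, up to equivalence, that is not a sum of two nonzero positive-semidefinite integral matrices. Hence $T$ is a sum of Gram matrices of $E_6$ and an even matrix of the shape treated in (a). Since $E_6\subseteq E_7$, it is enough to prove that $(A,E_7)$ is regular.

The lattice $E_7$ is obtained by Construction A from the words of the extended Hamming code whose last coordinate is zero, with that coordinate deleted. The other words give the nontrivial coset of $E_7$ in its dual. The code has a transitive automorphism group, and its weight enumerator of genus two is Maschke's polynomial
$$Q=\sum_ix_i^8+14\sum_{i<j}x_i^4x_j^4+168\,x_0^2x_1^2x_2^2x_3^2.$$
It follows that the four values $\theta_{E_7,\mu}(\tau,0)$ are the partial derivatives of $Q/8$ at the point $(\theta_{A_1,\mu}(\tau,0))_\mu$. This point is nonzero by (a). It remains to recall why the surface $Q=0$ is smooth.

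Put $y_i=x_i^4$, $\sigma=\sum y_i$ and $p=\prod x_i^2$. At a critical point, the equations $x_i\partial_iQ=0$ say that every $y_i$ is a root of $6y^2-7\sigma y-42p$. If $p=0$, then every $y_i$ is $0$ or $7\sigma/6$, which forces $\sigma=0$ and $x=0$. If $p\ne0$, let $a,b$ be the roots, labelled so that $a$ occurs $m\ge2$ times among the $y_i$. Then $ab\ne0$ and
$$a^2b^2=49\,a^mb^{4-m},\qquad6(a+b)=7(ma+(4-m)b).$$
For $m=2$ the first equation is absurd. For $m=3$ we get $b=49a$ and $b=-15a$, and for $m=4$ we get $b=\pm7a$ and $3b=11a$. So $Q$ has no nonzero critical point.
\end{proof}

\section{Gluing Siegel modular forms}

\subsection{The algebra of distributions}

Fix $k$. For $x\in X_g$ let $R_x$ be the continuous dual of $\widehat\cM_{k,x}$, and put
$$R=\bigoplus_{g\ge0}\ \bigoplus_{x\in X_g}R_x.$$
The transposes $R_x\otimes R_y\to R_{xy}$ of the restriction maps make $R$ a commutative algebra. By Theorem \ref{th:FJ}, for $x=[A]\in\mathcal A_s\subseteq X_g$ we have
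$$R_x=\bigoplus_{\rk T\le g-s}R(A,T),$$
where $R(A,T)$ is the space of $\Aut(A,T)$-coinvariants of the functionals of finite order on $\widehat J(A,T)$. Let $u\in R$ be evaluation at the cusp of $X_1$. Multiplication by $u$ is the transpose of $\Phi$, so it raises $g$ by one and is the identity on each summand $R(A,T)$.

To a functional of order $j$ in $R(A,T)$ we assign the \emph{type} $(\rk T,\det T,j)$. We order types lexicographically. We compose them by adding the first and last entries and multiplying the middle entries. The order is a well-ordering and is strictly compatible with composition. Filtering by type, we find that the associated graded space of $R(A,T)$ is $W(A,T)_{\Aut(A,T)}$, where
$$W(A,T)=\Sym(\Sym^2V)\otimes(\det V)^k\otimes\Theta(A,T)^*,\qquad V=\operatorname{Lie}A.$$
Here $\Sym^2V$ is the tangent space to $\HH_s$.

Let $A=A_1\times A_2$ and $T=T_1\oplus T_2$. The inclusion $\Sym^2V_1\oplus\Sym^2V_2\subseteq\Sym^2V$ and the restriction of theta functions to $(A_1\otimes T_1)\times(A_2\otimes T_2)$ define a map
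\begin{equation}\label{eq:mult}
W(A_1,T_1)\otimes W(A_2,T_2)\longrightarrow W(A,T).
\end{equation}

\begin{lemma}\label{lem:gr}
The product of $R$ respects the filtration by type. The product on the associated graded algebra is induced by \eqref{eq:mult}.
\end{lemma}
\begin{proof}
The Fourier--Jacobi coefficient of index $(T_1,T_2)$ of the restriction of $F$ is the finite sum
$$\sum_B\phi_{T_B}(F)(\tau_1\oplus\tau_2,\,z_1\oplus z_2),\qquad T_B=\begin{pmatrix}T_1&B\\B^\top&T_2\end{pmatrix}\ge0.$$
If $B\ne0$, then either $T_B$ is singular or $0<\det T_B<\det T_1\det T_2$, by Fischer's inequality. In both cases the term contributes a functional of smaller type. Applying functionals of orders $j_1$ and $j_2$ to the term $B=0$ gives a functional of order at most $j_1+j_2$ on $\widehat J(A,T)$, whose symbol is given by \eqref{eq:mult}.
\end{proof}

\subsection{Connected graphs}

Consider a monomial in elements of the spaces $R(A_i,T_i)$. We call $(\prod A_i,\bigoplus T_i)$ its \emph{underlying pair}. The underlying pair of $u$ is $(0,0)$.

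\begin{proposition}\label{prop:graphs}
There is a family of elements of $R$ of positive genus, each contained in one summand $R(A,T)$ of one $R_x$, with the following properties.
\begin{itemize}
\item[(i)] The monomials in these elements whose underlying pair is regular are linearly independent.
\item[(ii)] If $x$ is regular, then the monomials that lie in degree $x$ form a basis of $R_x$.
\end{itemize}
\end{proposition}
\begin{proof}
Write $A=\prod A_i$ and $T=\bigoplus T_j$ with indecomposable factors. These factors are unique as subvarieties and sublattices \cite[\S3]{CG}, \cite{Kn54}, so isomorphisms of pairs permute them. Let $I$ be the set of all the $A_i$ and $T_j$, and put $V_i=\operatorname{Lie}A_i$. We have
$$\Sym^2V=\bigoplus_i\Sym^2V_i\oplus\bigoplus_{i<i'}V_i\otimes V_{i'},\qquad\Theta(A,T)=\bigotimes_{i,j}\Theta(A_i,T_j).$$
Since $k$ is even, the isomorphism $(\det V)^k\cong\bigotimes(\det V_i)^k$ does not depend on the order of the factors. We obtain a canonical factorization
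$$W(A,T)=\bigotimes_{v\in I}W_v\otimes\bigotimes_{\{v,w\}\subseteq I}W_{vw}.$$
Here $W_{A_i}=W(A_i,0)$ and $W_{T_j}=\CC$. For $v\ne w$, the space $W_{vw}$ and a distinguished vector $e_{vw}$ in it are as follows.
$$\begin{array}{ccc}
\{v,w\}&W_{vw}&e_{vw}\\ \hline
\{A_i,A_{i'}\}&\Sym(V_i\otimes V_{i'})&1\\
\{A_i,T_j\}&\Theta(A_i,T_j)^*&\phi\mapsto\phi(0)\\
\{T_j,T_{j'}\}&\CC&1
\end{array}$$
In these terms, \eqref{eq:mult} inserts the vector $e_{vw}$ for every factor $v$ of $(A_1,T_1)$ and every factor $w$ of $(A_2,T_2)$. The pair $(A,T)$ is regular if and only if all the $e_{vw}$ are nonzero.

Whenever $e_{vw}\ne0$, choose a decomposition $W_{vw}=\CC e_{vw}\oplus W'_{vw}$ that is compatible with isomorphisms. In the first row we take for $W'_{vw}$ the part of positive degree. In the second row we choose, for each isomorphism class, a complement that is stable under the finite group $\Aut(A_i,T_j)$.

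Now let $(A,T)$ be regular. Expanding the tensor product gives $W(A,T)=\bigoplus_\gamma W(A,T,\gamma)$, where $\gamma$ runs over the simple graphs with vertex set $I$ and
$$W(A,T,\gamma)=\bigotimes_vW_v\otimes\bigotimes_{vw\in\gamma}W'_{vw}\otimes\bigotimes_{vw\notin\gamma}\CC e_{vw}.$$
For a triple $\Xi=(A,T,\gamma)$ put $\overline W(\Xi)=W(\Xi)_{\Aut(\Xi)}$. Then $W(A,T)_{\Aut(A,T)}$ is the direct sum of the $\overline W(\Xi)$ over the isomorphism classes of triples with underlying pair $(A,T)$.

Suppose the connected components of $\Xi$ are $m_1$ copies of $\Xi_1$, $m_2$ copies of $\Xi_2$, and so on, where the $\Xi_l$ are pairwise non-isomorphic. Then \eqref{eq:mult} gives an isomorphism $\bigotimes_lW(\Xi_l)^{\otimes m_l}\cong W(\Xi)$, and $\Aut(\Xi)=\prod_l\Aut(\Xi_l)\wr S_{m_l}$. Taking coinvariants, we see that multiplication is an isomorphism
\begin{equation}\label{eq:sym}
\bigotimes_l\Sym^{m_l}\overline W(\Xi_l)\longrightarrow\overline W(\Xi).
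\end{equation}

For each class of nonempty connected triples $\Xi=(A,T,\gamma)$ with $(A,T)$ regular, choose a basis of $\overline W(\Xi)$ that is homogeneous with respect to the order. Lift it to the summand $R(A,T)$ in genus $\dim A+\rk T$. Our family consists of these lifts together with $u$. Fix $x=[A]$ and a summand $R(A,T)\subseteq R_x$ with $(A,T)$ regular. By Lemma \ref{lem:gr} and \eqref{eq:sym}, the symbols of the monomials of degree $x$ with underlying pair $(A,T)$ form a basis of $W(A,T)_{\Aut(A,T)}$. This gives (i). Part (ii) follows by induction on the type.
\end{proof}

\subsection{Proof of Theorem \ref{th:glue}}

Fix $g\ge2$. The restriction maps and the conditions of Definition \ref{def:glue} define a complex of coherent sheaves on $X_g$,
\begin{equation}\label{eq:complex}
\cM_k\longrightarrow\cK_k\longrightarrow\cK_k\oplus\bigoplus_{a+b+c=g}m_{a,b,c*}(\cM_k^{\boxtimes3}),\qquad\cK_k=\bigoplus_{a+b=g}m_{a,b*}(\cM_k^{\boxtimes2}).
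\end{equation}
Here $a,b,c\ge1$, and $m_{a,b,c}$ is the triple product map. Let $\cH_k$ be the middle cohomology sheaf, and let $\Ob_k(g)$ be the space $\Ob_g$ of the coalgebra $\bigoplus_hM_k(h)$. Taking global sections gives a map
\begin{equation}\label{eq:serre}
\Ob_k(g)\longrightarrow H^0(X_g,\cH_k).
\end{equation}
For sufficiently divisible $\nu$, the complex in weight $k+\nu$ is the complex in weight $k$ tensored with the ample line bundle $\cM_\nu$. Serre vanishing, applied to the kernels and images in \eqref{eq:complex}, therefore shows that \eqref{eq:serre} is bijective for all large $k$.

\begin{lemma}\label{lem:support}
The sheaf $\cH_k$ vanishes at every regular point.
\end{lemma}
\begin{proof}
Let $x$ be regular. We may check exactness after completing at $x$. The product maps are finite, so $\widehat\cK_{k,x}$ is the dual of $\bigoplus_{yz=x}R_y\otimes R_z$, where $y$ and $z$ have positive genus. An element killed by the second arrow is thus a bilinear form $\beta$ of total degree $x$ that satisfies \eqref{eq:beta}.

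If $yz=x$, then $y$ and $z$ are regular, by the factorization of $\Theta(A,T)$. So the monomials of Proposition \ref{prop:graphs} give bases of $R_x$, $R_y$ and $R_z$. By Lemma \ref{lem:mono}, the value of $\beta$ on two monomials depends only on the monomial that is their product. Hence $\beta(r,r')=\ell(rr')$ for some $\ell\in R_x^*=\widehat\cM_{k,x}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:glue}]
(i) For $g\le8$ we have $\cH_k=0$ by Lemmas \ref{lem:regular} and \ref{lem:support}. Now use \eqref{eq:serre}.

(ii) By Lemmas \ref{lem:thetazero} and \ref{lem:support}, the support of $\cH_k$ is covered by the zero loci of the countably many series $\theta_\Lambda$. An irreducible complex variety is not a countable union of proper subvarieties, so finitely many of them suffice. A product of theta series is again a theta series. By the Nullstellensatz there is therefore a theta series $\theta$, of positive weight $w$ divisible by $\nu$, that annihilates $\cH_k$. If $f$ is a gluing datum of weight $k$, then $\theta^jf$ maps to zero in $H^0(X_g,\cH_{k+jw})$ for every $j\ge1$. Once $j$ is so large that \eqref{eq:serre} is bijective in weight $k+jw$, the datum $\theta^jf$ extends.
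\end{proof}

\section{The universal tower}

\begin{lemma}\label{lem:pi1}
Every $Y_n$ is simply connected.
\end{lemma}
\begin{proof}
The group $\Orth^+(\II_{n,2})$ is generated by the reflections in vectors of norm two \cite{Kn81}; see also \cite{GHS}. These reflections have fixed points in the contractible domain $\cD(\II_{n,2})$, so the quotient is simply connected by \cite{Arm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:stable}]
(i) The homology of $Y_\infty$ is the direct limit of the homology along the tower. It vanishes in odd degrees by Theorem \ref{th:BLMM}. At the stage $2U\oplus\Lambda$ we have $k=2+\rk\Lambda/2$, so $c\mapsto\kappa_g(c)/\theta_\Lambda$ takes values in $M^\theta(g)$. By Theorem \ref{th:KM} these maps are compatible with the transition maps and with the coproducts. By Theorem \ref{th:additive}, at all late stages they are injective with image $M_k(g)/\theta_\Lambda$. Every positive-definite even unimodular lattice is eventually a summand of $\Lambda$, so these images exhaust $M^\theta(g)$. We obtain an isomorphism of coalgebras $H_*(Y_\infty)\cong\bigoplus_gM^\theta(g)$.

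(ii) Let $f$ be a gluing datum for this coalgebra. After multiplication by a theta series it is holomorphic, and by Theorem \ref{th:glue}(ii) it extends after multiplication by a second one. Dividing the extension by both series shows that $f$ extends. Hence $\Ob_g=0$ for all $g\ge2$.

Let $P_g\subseteq H_{2g}(Y_\infty,\QQ)$ be the primitive subspace, so that $P_g\otimes\CC\cong P^\theta(g)$. A projection onto $P_g$ is a class in $H^{2g}(Y_\infty,P_g)$. Choosing one for each $g$ gives a map
$$Y_\infty\longrightarrow\prod_{g\ge1}K(P_g,2g).$$
The rational homology of the target is $\Sym(\bigoplus P_g)$, and the induced map of coalgebras is the identity on primitive elements. It is bijective by Lemma \ref{lem:free}(ii). By Lemma \ref{lem:pi1} the space $Y_\infty$ is simply connected, so the map is a rational homotopy equivalence by the Whitehead--Serre theorem.
\end{proof}

\section{The lattices \texorpdfstring{$\II_{n,2}$}{II(n,2)}}

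In this section we prove Theorem \ref{th:finite}.

\subsection{Large dimension}

Fix $g$ and let $n>4g+2$. By Theorems \ref{th:BLMM} and \ref{th:additive}, the ring $H^*(Y_n)$ agrees through degree $2g+1$ with the dual of $\bigoplus_hM_k(h)$. By Lemma \ref{lem:free}(i), it has $\dim P_k(g)$ generators and $\dim\Ob_k(g)$ relations in degree $2g$.

\begin{proof}[Proof of Theorem \ref{th:finite}(i) and (iii)]
By Theorem \ref{th:glue}(i) there are no relations through degree $16$ when $n$ is large. As in the previous section, we obtain a map $Y_n\to\prod_{g\le8}K(P_g,2g)$, where now $P_g\otimes\CC\cong P_k(g)$. It is an isomorphism on rational homology through degree $17$, and hence on rational homotopy through degree $16$. The homotopy groups of the simply connected variety $Y_n$ are finitely generated, so (i) follows.

We have $\dim M_k(g)\asymp k^{g(g+1)/2}$, and the spaces $M_k(a)\otimes M_k(g-a)$ with $0<a<g$ grow more slowly. Thus $\dim P_k(g)\asymp k^{g(g+1)/2}$. By Lemmas \ref{lem:regular} and \ref{lem:support}, the sheaf $\cH_k$ is supported on $X_{g-6}$, which has dimension $(g-6)(g-5)/2$. The bound on the relations follows from \eqref{eq:serre}.
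\end{proof}

\begin{proof}[Proof of Theorem \ref{th:finite}(iv) for large $n$]
Let $m:X_1^g\to X_g$ be the product map. The continuous duals of the completed stalks of
$$\cM_k\longrightarrow(m_*\cM_k^{\boxtimes g})^{S_g}$$
are the homogeneous parts of the multiplication $\Sym^g(\bigoplus_{x\in X_1}R_x)\to R$. All points of $X_1$ are regular, so the elements of genus one in Proposition \ref{prop:graphs} form a basis of $\bigoplus_{x\in X_1}R_x$. The underlying lattice of a monomial in them is a sum of lattices of rank one, so its underlying pair is regular by Lemma \ref{lem:regular}(a). By Proposition \ref{prop:graphs}(i) the multiplication is injective, and so the map of sheaves is surjective. By Serre vanishing, $M_k(g)$ surjects onto $(M_k(1)^{\otimes g})^{S_g}$ for large $k$. The cup product is the transpose of this map.
\end{proof}

\subsection{The relation caused by \texorpdfstring{$E_8$}{E8}}

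\begin{proof}[Proof of Theorem \ref{th:finite}(ii)]
The class $Z(E_8)\in H^{16}(Y_n)$ is nonzero by Lemma \ref{lem:Sigma}. Let $s\in\{1,2\}$, let $\tau_0\in\HH_s$ be a zero of $\theta_{E_8}=E_4$, and put $\alpha=Z_s(\tau_0)\in H^{2s}(Y_n)$. Every copy of $E_8$ in $\II_{n,2}$ has orthogonal complement $\II_{n-8,2}$. By Theorem \ref{th:KM}(ii), the class $\alpha$ pulls back to zero on every component of the cycle defining $Z(E_8)$. The projection formula gives
$$Z(E_8)\cup\alpha=0.$$
By Theorem \ref{th:additive}, $\alpha$ is nonzero as soon as some form in $M_k(s)$ is nonzero at $\tau_0$.

If $n\equiv10\bmod24$, then $6\mid k$ and we take $s=1$ and the form $E_6^{k/6}$. In general we take $s=2$. By Igusa \cite{Ig}, the ring of forms of genus two and even weight is the polynomial ring $\CC[E_4,E_6,\chi_{10},\chi_{12}]$. Hence $E_4$ has a zero at which $E_6\chi_{10}\ne0$, and this zero is not on the boundary because $\chi_{10}$ is a cusp form. Every even $k\ge16$ is the weight of a monomial in $E_6$ and $\chi_{10}$.
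\end{proof}

\begin{remark}\label{rk:nonuni}
For other lattices freeness can fail in degree four, however large the dimension is. Let $L=\II_{n,2}\oplus A_1$, and let $H$ be the reduced divisor defined by the vectors of norm $1/2$ in $L'\setminus L$. Two non-proportional vectors of this kind have inner product in $\frac12+\ZZ$, so they do not span a positive-definite plane. Thus $H$ is smooth at neat level, with normal bundle $\mathcal L^{-1}$, and $H\cup(H+\lambda)=0$. Both factors have positive degree on a complete intersection curve, so both are nonzero.
\end{remark}

\subsection{The simple lattices}

The lattice $\II_{n,2}$ is simple for $n=10,18,26$. These three cases give the uniform statement in Theorem \ref{th:finite}(iv) by a pullback argument.

\begin{proof}[Proof of Theorem \ref{th:finite}(iv) for $g\le8$]
Write $n=n_0+24j$ with $n_0\in\{10,18,26\}$, and put $k_0=1+n_0/2$. Then $M_k(1)=E_{k_0}M_{12j}(1)$. On $Y_{n_0}$ we have $Z_1=-\lambda E_{k_0}$, and $\lambda^g\ne0$ by Lemma \ref{lem:Sigma}.

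By Theorem \ref{th:additive}, an element of $\Sym^gH^2(Y_n)$ is a homogeneous polynomial $p$ of degree $g$ on $M_k(1)$. Suppose its cup product is zero. Pulling back to $Y_{n_0}$ along a sum of $j$ Niemeier lattices, we find
$$p(E_{k_0}f_1\cdots f_j)=0$$
whenever the $f_i$ are theta series of Niemeier lattices. These series give $19>g$ distinct points of the projective line $\mathbb P(M_{12}(1))$, so the identity holds for all $f_i\in M_{12}(1)$. Every element of $M_{12j}(1)$ is a binary form in $E_4^3$ and $\Delta$, and so it is a constant times such a product. Hence $p=0$.
\end{proof}

In degree four the whole ring is explicit for every $n$. The restrictions of $E_4$, $E_6$ and $\chi_{12}$ freely generate the ring of symmetric forms on $\HH_1\times\HH_1$, and $\chi_{10}$ generates the kernel of restriction \cite{Ig}. Thus $\Ob_k(2)=0$ and $P_k(2)=\chi_{10}M_{k-10}(2)$. The first cases are listed in Table \ref{tab}.

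\begin{table}[htbp]
\caption{Generators of $H^*(Y_n)$ in degrees two and four.}\label{tab}
$$\begin{array}{l|ccccccc}
n&10&18&26&34&42&50&58\\ \hline
\text{Generators of degree }2&1&1&1&2&2&2&3\\
\text{Generators of degree }4&0&1&1&1&3&4&5\\
\dim H^4(Y_n)&1&2&2&4&6&7&11
\end{array}$$
\end{table}

\begin{remark}\label{rk:simple}
If the algebra of modular forms for $\Orth^+(\II_{n,2})$ is free, then $Y_n$ is the complement of a curve in a weighted projective space, so $\dim H^4(Y_n)=1$. For the simple lattices $\II_{18,2}$ and $\II_{26,2}$ this is prevented by the Siegel cusp forms $\chi_{10}$ and $E_4\chi_{10}$. That these two algebras are not free was already known from \cite{VS}.
\end{remark}

\end{document}
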